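\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}^3}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Linking numbers and the spectrum of curl]{Linking numbers of closed geodesics\\ and the spectrum of curl}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic behavior of the linking numbers of closed geodesics in a hyperbolic rational homology $3$-sphere. Up to a power saving error, the eigenvalues of the linking matrix of the geodesics of length at most $L$ equal $e^{2L}$ times an explicit function of the eigenvalues of curl. The linking number of two random such geodesics has size $L$ and a non-Gaussian limit law, which we compute.
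\end{abstract}

\maketitle

\section{Introduction}

Let $\HH$ be hyperbolic $3$-space, $\Gamma$ a torsion-free cocompact lattice in $G=\PSL_2(\C)$, and $M=\Gamma\bs\HH$ the resulting oriented manifold, of volume $V$. We assume that $H_1(M;\Q)=0$. Then any two disjoint oriented closed curves $\alpha,\beta$ in $M$ have a linking number $\lk(\alpha,\beta)\in\Q$.

Let $\PP(L)$ be the set of oriented primitive closed geodesics of length at most $L$. The prime geodesic theorem (see \cite{Mar}) says that
\begin{equation}\label{pgt}
\#\PP(L)\sim \frac{e^{2L}}{2L}.
\end{equation}
These geodesics equidistribute together with their holonomies \cite{MMO}, and the integrals of a smooth function over them obey a central limit theorem (\cite{Lal1}, \cite{CaS}). The problem we solve here is to describe how they are linked with one another.

\medskip
Questions of this kind have mostly been studied for periodic orbits of flows on $3$-manifolds. Following Arnold's interpretation of helicity (see \cite{Vog}), Contreras \cite{Con} and Coles and Sharp \cite{CoS} found the limiting average of the linking number of two orbits divided by the product of their periods. For the modular surface, Ghys \cite{Ghy} identified the linking number of an orbit with the missing trefoil, and Sarnak \cite{Sar} showed that it has a Cauchy distribution. In our setting the average is identically zero, since a geodesic can be reversed, so all of the information lies in the fluctuations. To our knowledge, neither their size nor their distribution has been determined before. The closest result is in one dimension lower, where Lalley \cite{Lal2} showed that the fluctuations of self-intersection numbers on a hyperbolic surface are governed by a Gaussian quadratic form.

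The answer involves the operator $\mathrm{curl}=*d$ on coexact $1$-forms. Write its eigenvalues, with multiplicity, as
\[ \cdots\le\mu_{-2}\le\mu_{-1}<0<\mu_1\le\mu_2\le\cdots, \]
and put
\begin{equation}\label{kappa}
\kappa_j=\frac{\pi\coth(\pi\mu_j/2)}{2V(1+\mu_j^2)}.
\end{equation}
We set $\lk(\alpha,\beta)=0$ when $\alpha$ and $\beta$ meet, and call the real symmetric matrix
\[ \Lambda_L=\bigl(\lk(\alpha,\beta)\bigr)_{\alpha,\beta\in\PP(L)} \]
the \emph{linking matrix}. Let $\lambda_1(L)\ge\lambda_2(L)\ge\cdots$ be its positive eigenvalues and $\lambda_{-1}(L)\le\lambda_{-2}(L)\le\cdots$ its negative ones, both lists being continued by zeros. Our first result (Theorem \ref{thm1}) is that, for some $\eta>0$ and uniformly in $j$,
\begin{equation}\label{main1}
\lambda_j(L)=\frac{\pi\coth(\pi\mu_j/2)}{4V(1+\mu_j^2)}\,e^{2L}+O\bigl(e^{(2-\eta)L}\bigr).
\end{equation}
So the linking numbers recover the spectrum of curl one eigenvalue at a time, signs included. In particular the norm of $\Lambda_L$ detects the first eigenvalue of the Laplacian on coexact $1$-forms, the quantity which Lin and Lipnowski \cite{LL} relate to the Seiberg--Witten equations.

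Our second result (Theorem \ref{thm2}) gives the distribution of the entries. If $\alpha$ and $\beta$ are chosen independently and uniformly from $\PP(L)$, then
\begin{equation}\label{main2}
\frac{\lk(\alpha,\beta)}{L}\longrightarrow\sum_{j\ne0}\kappa_jZ_jZ_j'
\end{equation}
in distribution, where the $Z_j,Z_j'$ are independent standard normal variables. It follows that almost every pair of closed geodesics is linked.

\medskip
Here is an outline of the argument. In Section \ref{secformula} we expand $\lk(\alpha,\beta)$ in products of periods of curl eigenforms over $\alpha$ and $\beta$. The use of the Green operator for this purpose is due to Vogel \cite{Vog}, and a spectral formula of this type was given by Boulanger \cite{Bou}. We use the wave kernel, which makes a truncated expansion exact unless the two curves are very close. In Section \ref{seccorr} we compute the correlations of an eigenform along the geodesic flow, and in Section \ref{secequi} we transfer the computation to closed geodesics. For this we refine Margulis' mixing argument (\cite{Mar}, \cite{EM}, \cite{MMO}) so that it treats two points on the same geodesic at any separation.

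The main difficulty is the singularity of the linking kernel. The inverse of curl is not a Hilbert--Schmidt operator, as $\sum\mu_j^{-2}$ diverges. However, the periods of the $j$th eigenform turn out to have variance of order $|\mu_j|^{-1}$ per unit length. This gain occurs once for each geodesic, and leads to the convergent sum $\sum\mu_j^{-4}$. Hence $\Lambda_L$ is close to a matrix of low rank. We deduce (\ref{main1}) in Section \ref{secmatrix} and (\ref{main2}) in Section \ref{seclaw}, following the usual treatment of kernel matrices and degenerate $U$-statistics (cf.\ \cite{KG}, \cite{Lal2}). We have not made $\eta$ explicit, and we do not treat manifolds with positive first Betti number.

\section{A spectral formula for linking numbers}\label{secformula}

\subsection{The setup}
Throughout, $j$ runs over the nonzero integers and implied constants may depend on $M$. Choose an orthonormal basis $\{\omega_j\}$ of real coexact $1$-forms with $*d\omega_j=\mu_j\omega_j$. Then $\Delta\omega_j=\mu_j^2\omega_j$, where $\Delta\ge0$ is the Hodge Laplacian. Weyl's law for curl \cite{Bar} states that
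\begin{equation}\label{weyl}
|\mu_j|^3\sim 6\pi^2|j|/V\quad\text{as } j\to\pm\infty.
\end{equation}
By the Sobolev inequality, a smooth form $\omega=\sum a_j\omega_j$ satisfies
\begin{equation}\label{sob}
\|\omega\|_{C^1}^2\ll\sum a_j^2\mu_j^6 .
\end{equation}

Let $\varphi_t$ be the geodesic flow on the unit tangent bundle $SM$, and $m$ the Liouville probability measure. For a function $f$ on $SM$, let $\|f\|_{\Lip}$ be the sum of its sup norm and its Lipschitz constant. We identify a closed geodesic $\gamma$, of length $\ell(\gamma)$, with a periodic orbit, and write $\int_\gamma f$ for the integral over one period. A $1$-form $\omega$ is regarded as the function $v\mapsto\omega(v)$ on $SM$, so that $\|\omega\|_{\Lip}\ll\|\omega\|_{C^1}$. The periods of the eigenforms are
\[ P_j(\gamma)=\int_\gamma\omega_j . \]
Finally, $\lk(\alpha,\beta)$ is by definition the intersection number of $\alpha$ with a rational $2$-chain bounded by $\beta$. The curves need not be simple.

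\subsection{The formula}
Fix a real even function $b\in C_c^\infty(-1,1)$ with $\int b=1$, and put $\psi(x)=\int b(t)\cos(tx)\,dt$. This is an even Schwartz function with $\psi(0)=1$.

\begin{prop}\label{formula}
If $\alpha$ and $\beta$ are closed geodesics and $\dist(\alpha,\beta)>\rho>0$, then
\[ \lk(\alpha,\beta)=\sum_j\frac{\psi(\rho\mu_j)}{\mu_j}P_j(\alpha)P_j(\beta). \]
\end{prop}

\begin{proof}
Let $T$ be the distributional $2$-form defined by $\int_M\omega\wedge T=\int_\alpha\omega$. It is closed, and $M$ has no harmonic $1$-forms, so $*T=\sum P_j(\alpha)\omega_j$. Since $d\omega_j=\mu_j\,{*\omega_j}$, the smooth form $T_\rho=\psi(\rho\sqrt\Delta)T$ satisfies
\begin{equation}\label{Trho}
T_\rho=d\Bigl(\sum_j\frac{\psi(\rho\mu_j)}{\mu_j}P_j(\alpha)\omega_j\Bigr).
\end{equation}
From $1-\cos\tau x=x^2\int_0^\tau(\tau-s)\cos(sx)\,ds$ we get $T-T_\rho=\Delta U$, where
\[ U=\int b(t)\int_0^{\rho|t|}(\rho|t|-s)\cos(s\sqrt\Delta)T\,ds\,dt . \]
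The current $U$ is closed, so $T-T_\rho=d(d^*U)$. By finite propagation speed, $U$ is supported within distance $\rho$ of $\alpha$. Hence $T_\rho$ is a compactly supported Poincar\'e dual of $\alpha$ in $M\smallsetminus\beta$. If $S$ is a rational chain with $\partial S=\beta$, it follows that $\lk(\alpha,\beta)=\int_ST_\rho$. Now apply Stokes' theorem to (\ref{Trho}).
\end{proof}

\subsection{A crude bound}
For pairs which come very close to each other, the following will be enough.

\begin{lem}\label{crude}
For $\alpha,\beta\in\PP(L)$ we have $|\lk(\alpha,\beta)|\ll L^2$.
\end{lem}

\begin{proof}
We may assume the curves are disjoint. Let $100r$ be the injectivity radius of $M$, and call a geodesic simplex small if its diameter is at most $10r$. Fix a finite $r$-dense subset of $M$, and make it into a graph by joining points at distance at most $3r$.

Cut $\beta$ into $O(L)$ arcs of length at most $r$, and move each division point to a nearest vertex. This shows that $\beta$ differs from a closed path with $O(L)$ edges by the boundary of $O(L)$ small triangles. The path is a combination, with coefficients $O(L)$, of a fixed basis of cycles of the graph. Each basis cycle bounds a fixed rational chain of small triangles, obtained by subdividing and straightening any chain which it bounds. Thus $\beta$ bounds a chain $\sum q_iS_i$ of small triangles with $\sum|q_i|\ll L$.

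Now cut $\alpha$ into $O(L)$ arcs of length at most $r$. A slight generic perturbation of the division points gives a broken geodesic which is homotopic to $\alpha$ in $M\smallsetminus\beta$ and transverse to every $S_i$. Each of its segments meets each $S_i$ at most once.
\end{proof}

\section{Correlations of eigenforms}\label{seccorr}

For a smooth real coexact form $\omega=\sum a_j\omega_j$, put
\[ C_\omega(t)=\int_{SM}\omega(v)\,\omega(\varphi_tv)\,dm(v). \]
We compute this function by a mean value formula. Let $\Phi_\mu(t)=\sin(\mu t)/(\mu\sinh t)$ be the spherical function of $\HH$, and let
\begin{equation}\label{kmu}
k_\mu(t)=\frac{-\Phi_\mu'(t)}{(1+\mu^2)\sinh t}
=\frac{\mu^{-1}\sin\mu t\,\cosh t-\cos\mu t\,\sinh t}{(1+\mu^2)\sinh^3t}.
\end{equation}

\begin{lem}\label{mean}
Let $\omega$ be a coclosed $1$-form on $\HH$ with $\Delta\omega=\mu^2\omega$, and let $\xi$ be a covector at $x\in\HH$. If $dv$ is the uniform probability measure on the unit sphere $S_x$, then for $t>0$
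\[ \int_{S_x}\xi(v)\,\omega(\varphi_tv)\,dv=k_\mu(t)\langle\xi,\omega_x\rangle . \]
\end{lem}

\begin{proof}
Let $r$ be the distance from $x$, and put $Y=d\cosh r$ and $F=\langle\omega,Y\rangle$. Thus $F(\exp_xtv)=\sinh t\cdot\omega(\varphi_tv)$. The tensor $\nabla Y$ is $\cosh r$ times the metric. Hence $\nabla^*\nabla Y=-Y$, and $\langle\nabla\omega,\nabla Y\rangle=0$ because $\omega$ is coclosed. Bochner's formula gives $\nabla^*\nabla\omega=(\mu^2+2)\omega$. It follows that $\Delta F=(1+\mu^2)F$.

As $\xi(v)$ is a spherical harmonic of degree one, $y(t)=\int\xi(v)F(\exp_xtv)\,dv$ solves
\[ y''+2\coth t\;y'+\Bigl(1+\mu^2-\frac{2}{\sinh^2t}\Bigr)y=0 . \]
So does $\Phi_\mu'$, as one sees by differentiating $\Phi_\mu''+2\coth t\,\Phi_\mu'+(1+\mu^2)\Phi_\mu=0$. The indicial roots at $0$ are $1$ and $-2$, so the solutions bounded near $0$ are proportional. Comparing $y'(0)=\langle\xi,\omega_x\rangle/3$ with $\Phi_\mu''(0)=-(1+\mu^2)/3$ gives the lemma.
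\end{proof}

Apply the lemma to $\omega_j$ with $\xi=(\omega_i)_x$, and integrate over $x\in M$. By orthonormality,
\begin{equation}\label{Cform}
C_\omega(t)=\frac1V\sum_ja_j^2\,k_{\mu_j}(t).
\end{equation}
The Cauchy--Schwarz inequality now gives $|k_{\mu_j}(t)|\le k_{\mu_j}(0)=1/3$, while (\ref{kmu}) gives $|k_\mu(t)|\le(t\cosh t+\sinh t)/\sinh^3t$. So $k_{\mu_j}(t)\ll e^{-t}$ for $t\ge0$, uniformly in $j$.

To integrate $k_\mu$, we write
\[ 2(1+\mu^2)k_\mu(t)=\frac{d}{dt}\Bigl(\coth t-\frac{\sin\mu t}{\mu\sinh^2t}\Bigr)+\frac{1-\cos\mu t}{\sinh^2t}. \]
The expression in parentheses tends to $0$ as $t\to0$ and to $1$ as $t\to\infty$. Using $\sinh^{-2}t=4\sum_{n\ge1}ne^{-2nt}$ in the last term, we find
\[ 2(1+\mu^2)\int_0^\infty k_\mu(t)\,dt=1+\sum_{n\ge1}\frac{2\mu^2}{\mu^2+4n^2}=\frac{\pi\mu}2\coth\frac{\pi\mu}2 . \]
We have proved the following.

\begin{prop}\label{corr}
Define $\sigma_j>0$ by $\sigma_j^2=\mu_j\kappa_j$, so that $\sigma_j^2\ll|\mu_j|^{-1}$. Then $C_\omega(t)\ll e^{-t}\|\omega\|_{L^2}^2$ for $t\ge0$, and
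\[ 2\int_0^\infty C_\omega(t)\,dt=\sum_ja_j^2\sigma_j^2 . \]
\end{prop}

\section{Pairs of points on closed geodesics}\label{secequi}

\subsection{A lattice point count}
Normalize Haar measure on $G$ so that $\Gamma\bs G$ has volume $1$. We use exponential mixing in the following form (\cite{Moo}, \cite{KM}). There are $\theta>0$ and an integer $n$ such that, for smooth $\chi_1,\chi_2$ on $\Gamma\bs G$ and $g\in G$,
\begin{equation}\label{mix}
\int_{\Gamma\bs G}\chi_1(x)\chi_2(xg)\,dx=\int\chi_1\int\chi_2+O\bigl(\|g\|^{-\theta}\|\chi_1\|_{C^n}\|\chi_2\|_{C^n}\bigr).
\end{equation}

In the upper half space model, let $w_0$ be the upward unit vector at height $1$ above $0$. Put
\[ A_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
Q(u,u')=\begin{pmatrix}1&u\\u'&1\end{pmatrix}\quad(uu'\ne1), \]
viewed as M\"obius transformations. Then $\varphi_tw_0=A_tw_0$, and the geodesic tangent to $Q(u,u')w_0$ runs from $u$ to $1/u'$. Given $w=hw_0\in S\HH$ with $h\in G$, we call $(u,u')$ the coordinates at $w$ of the oriented geodesic tangent to $hQ(u,u')w_0$. Another choice of $h$ replaces them by $(\zeta u,\zeta^{-1}u')$ with $|\zeta|=1$. For $g\in\Gamma\smallsetminus\{1\}$ we write $\ell(g)$ for the translation length, and orient the axis in the direction of translation.

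\begin{lem}\label{count}
There are $\delta_0,C_1>0$ with the following property. Let $L$ be large, $\eps=e^{-\delta_0L}$, $0\le t\le L/2$ and $w\in S\HH$. Then the number of $g\in\Gamma$ with $3L/4<\ell(g)\le L$, whose axis has coordinates $|u|\le\eps$ and $|u'|\le\eps e^{-t}$ at $w$, is
\[ C_1\eps^4e^{2L-2t}(1+O(\eps)), \]
uniformly in $t$ and $w$.
\end{lem}

\begin{proof}
We take $\delta_0\le1/2$. For a real number $p$, let $E_p$ be the set of $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ with
\[ |b/a|,\ |c/a|\le\eps+p\eps^2,\qquad \tfrac34L-t-p\eps<2\log|a|\le L-t+p\eps . \]
Haar measure is a constant multiple of $|a|^2\,d^2a\,d^2(b/a)\,d^2(c/a)$. So for bounded $p$,
\begin{equation}\label{volE}
\vol(E_p)=C_1\eps^4e^{2L-2t}(1+O(\eps)).
\end{equation}

We first compare the elements to be counted with these sets. Write $h^{-1}gh=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and let $z$ be its eigenvalue with $|z|=e^{\ell(g)/2}$. The matrix $h^{-1}gh-z^{-1}I$ has rank one. Its upper left entry is nonzero exactly when the axis has finite coordinates $(u,u')$, and then
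\begin{equation}\label{rankone}
\begin{pmatrix}a-z^{-1}&b\\c&d-z^{-1}\end{pmatrix}
=\frac{z-z^{-1}}{1-uu'}\begin{pmatrix}1&-u\\u'&-uu'\end{pmatrix}.
\end{equation}
If $g$ is counted, then $|z|^{-2}\le\eps$ and (\ref{rankone}) gives $a=z(1+O(\eps))$. If instead $A_{-t}h^{-1}gh\in E_0$, then $|a|^{-2}\le\eps$, and the same conclusion follows from
\[ z+z^{-1}=a+d=a\bigl(1+(b/a)(c/a)+a^{-2}\bigr). \]
In either case (\ref{rankone}) yields
\[ b/a=-u(1+O(\eps)),\qquad c/a=u'(1+O(\eps)),\qquad 2\log|a|=\ell(g)+O(\eps). \]
Left multiplication by $A_{-t}$ fixes $b/a$, multiplies $c/a$ by $e^t$, and lowers $2\log|a|$ by $t$. Hence, for an absolute constant $p>0$,
\[ A_{-t}h^{-1}gh\in E_{-p}\ \Longrightarrow\ g\text{ is counted}\ \Longrightarrow\ A_{-t}h^{-1}gh\in E_p . \]

Next let $W$ be a symmetric neighborhood of the identity in $G$ of radius $\eps^2$. For bounded $q$, all entries of an element of $E_q$ have modulus at most $2|a|$. So multiplying on both sides by elements of $W$ changes each entry by $O(\eps^2|a|)$. Thus $WE_qW\subset E_{q+p'}$ for an absolute constant $p'$.

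Take a smooth $\chi\ge0$ supported in $W$, with $\int\chi=1$ and $\|\chi\|_{C^n}\ll\eps^{-2n-12}$. Put $\chi_1(x)=\sum_{g\in\Gamma}\chi(A_{-t}h^{-1}gx)$ and $\chi_2(x)=\sum_{g\in\Gamma}\chi(h^{-1}gx)$. As $\Gamma\bs G$ is compact, these obey the same bound as $\chi$, uniformly in $h$ and $t$. Unfolding gives
\begin{align*}
I_q&:=\int_{E_q}\int_{\Gamma\bs G}\chi_1(x)\chi_2(xy)\,dx\,dy\\
&\phantom{:}=\sum_{g\in\Gamma}\iint\chi(h_1)\chi(h_2)\mathbf 1_{E_q}(h_1^{-1}A_{-t}h^{-1}gh\,h_2)\,dh_1\,dh_2 .
\end{align*}
Therefore our count lies between $I_{-p-p'}$ and $I_{p+p'}$. Every $y\in E_q$ has $\|y\|\gg e^{L/8}$, since $t\le L/2$. So (\ref{mix}) gives
\[ I_q=\vol(E_q)\bigl(1+O(\eps^{-4n-24}e^{-\theta L/8})\bigr). \]
The relative error is $O(\eps)$ if $\delta_0$ is small enough, and (\ref{volE}) finishes the proof.
\end{proof}

\subsection{Equidistribution}
The function $f_2\circ\varphi_t$ below may have Lipschitz constant as large as $e^{L/2}$. The thin shape of the region in Lemma \ref{count} is what keeps this out of the error term.

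\begin{prop}\label{equi}
There is $\delta_1>0$ such that, for Lipschitz functions $f_1,f_2$ on $SM$ and $0\le t\le L/2$,
\[ \sum_{\gamma\in\PP(L)}\int_\gamma f_1\cdot(f_2\circ\varphi_t)
=\frac{e^{2L}}2\int f_1\cdot(f_2\circ\varphi_t)\,dm+O\bigl(e^{(2-\delta_1)L}\|f_1\|_{\Lip}\|f_2\|_{\Lip}\bigr). \]
\end{prop}

\begin{proof}
We may assume that $L$ is large and that both norms equal $1$. Put $F=f_1\cdot(f_2\circ\varphi_t)$. Let $\tilde\nu$ be the measure on $S\HH$ obtained by summing the length measures on the oriented axes of all $g\in\Gamma$ with $3L/4<\ell(g)\le L$. It descends to a measure $\nu$ on $SM$, in which a primitive orbit $\gamma$ occurs once for each multiple of $\ell(\gamma)$ in $(3L/4,L]$. By (\ref{pgt}), the left side of the proposition is $\int F\,d\nu+O(Le^{3L/2})$.

With $\eps$ as in Lemma \ref{count} and $w=hw_0$, let
\[ D(w)=\{\varphi_s(hQ(u,u')w_0):\ |u|\le\eps,\ |u'|\le\eps e^{-t},\ |s|\le\eps\}. \]
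This does not depend on the choice of $h$, and $D(gw)=gD(w)$ for $g\in G$. Both $Q(u,u')$ and $A_{-t}Q(u,u')A_t=Q(e^{-t}u,e^tu')$ are within $O(\eps)$ of the identity. So for $v\in D(w)$ we have $\dist(v,w)\ll\eps$ and $\dist(\varphi_tv,\varphi_tw)\ll\eps$, whence $F(v)=F(w)+O(\eps)$.

By Lemma \ref{count},
\[ \tilde\nu(D(w))=2C_1\eps^5e^{2L-2t}(1+O(\eps)). \]
The lift $\tilde m$ of $m$ is a constant multiple of $|1-uu'|^{-4}d^2u\,d^2u'\,ds$. Hence
\[ m_0:=\tilde m(D(w))=C_2\eps^5e^{-2t}(1+O(\eps)) \]
for a constant $C_2>0$. Let $R=\Gamma\bs\{(v,w):v\in D(w)\}$. The quantity $\tilde m\{w:v\in D(w)\}$ is independent of $v$, and computing the $\tilde m\times\tilde m$ measure of $R$ in both orders shows that it equals $m_0$. Integrating $F(v)$ over $R$ against $\tilde\nu\times\tilde m$ in both orders, we get
\[ m_0\int F\,d\nu=\int_{SM}\bigl(F(w)+O(\eps)\bigr)\,\tilde\nu(D(w))\,dm(w). \]
Thus $\int F\,d\nu=(2C_1/C_2)\,e^{2L}\bigl(\int F\,dm+O(\eps)\bigr)$. Taking $F=1$ and comparing with (\ref{pgt}) shows that $2C_1/C_2=1/2$.
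\end{proof}

\subsection{The mean square of the periods}
From now on we fix $\delta$ with $0<\delta<\min(\delta_1,1/2)$.

\begin{prop}\label{cov}
For a smooth real coexact form $\omega=\sum a_j\omega_j$,
\[ \sum_{\gamma\in\PP(L)}\Bigl(\int_\gamma\omega\Bigr)^2=\frac{e^{2L}}2\sum_ja_j^2\sigma_j^2+O\Bigl(e^{(2-\delta)L}\sum_ja_j^2\mu_j^6\Bigr). \]
\end{prop}

\begin{proof}
The function $t\mapsto\int_\gamma\omega\cdot(\omega\circ\varphi_t)$ is even with period $\ell(\gamma)$, and its integral over a period is $(\int_\gamma\omega)^2$. So the left side equals
\[ 2\int_0^{L/2}\sum_{\gamma\in\PP(L)\smallsetminus\PP(2t)}\int_\gamma\omega\cdot(\omega\circ\varphi_t)\,dt . \]
Proposition \ref{equi} applies both to $\PP(L)$ and to $\PP(2t)$, and turns this into
\[ \int_0^{L/2}(e^{2L}-e^{4t})C_\omega(t)\,dt+O\bigl(Le^{(2-\delta_1)L}\|\omega\|_{C^1}^2\bigr), \]
where we have assumed, as we may, that $\delta_1\le2$. By Proposition \ref{corr}, the integral is $\frac12e^{2L}\sum a_j^2\sigma_j^2+O(e^{3L/2}\|\omega\|_{L^2}^2)$. We conclude by (\ref{sob}).
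\end{proof}

\section{The linking matrix}\label{secmatrix}

\subsection{Approximation by matrices of low rank}
Write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, whose square is the sum of the squares of the entries. For $J\ge1$, let $B_J$ be the matrix indexed by $\PP(L)$ with entries
\[ B_J(\alpha,\beta)=\sum_{|j|\le J}\frac{P_j(\alpha)P_j(\beta)}{\mu_j}. \]

\begin{prop}\label{lowrank}
For $L$ large and $1\le J\le e^{\delta L/50}$,
\[ \|\Lambda_L-B_J\|_{\HS}^2\ll J^{-1/3}e^{4L}. \]
\end{prop}

\begin{proof}
Let $\rho=e^{-\delta L/7}$, and call a pair $(\alpha,\beta)$ close if $\dist(\alpha,\beta)\le\rho$.

We begin by counting close pairs. Apply Proposition \ref{equi} with $t=0$ and $f_2=1$, taking for $f_1$ a bump function of the base point which is $1$ on a ball of radius $3\rho$, is supported in the concentric ball of radius $4\rho$, and has $\|f_1\|_{\Lip}\ll\rho^{-1}$. We find that the geodesics in $\PP(L)$ spend a total time
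\[ \ll e^{2L}(\rho^3+e^{-\delta L}\rho^{-1})\ll\rho^3e^{2L} \]
in any ball of radius $3\rho$. Their total length is $O(e^{2L})$. So the set of $(\alpha,s,\beta,s')$ with $\dist(\alpha(s),\beta(s'))\le3\rho$ has measure $O(\rho^3e^{4L})$. Each close pair contributes at least $\rho^2$, so there are $O(\rho e^{4L})$ close pairs.

By (\ref{weyl}) and (\ref{sob}) we have $P_j(\gamma)\ll L|j|$, so $B_J(\alpha,\beta)\ll L^2J^3$. Together with Lemma \ref{crude}, this shows that the close pairs contribute
\[ \ll\rho L^4J^6e^{4L}\ll J^{-1/3}e^{4L}. \]

For the other pairs, Proposition \ref{formula} gives
\[ \lk(\alpha,\beta)-B_J(\alpha,\beta)=\sum_jx_jP_j(\alpha)P_j(\beta),\qquad
x_j=\frac{\psi(\rho\mu_j)-\mathbf 1_{|j|\le J}}{\mu_j}. \]
We sum the square of the right side over all pairs. Put $d_j=|\mu_j|^{-1}+e^{-\delta L}\mu_j^6$. Apply Proposition \ref{cov} first to the smooth form $\sum x_jP_j(\beta)\omega_j$, and then to each $\omega_j$. This gives
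\[ \sum_{\alpha,\beta}\Bigl(\sum_jx_jP_j(\alpha)P_j(\beta)\Bigr)^2
\ll e^{2L}\sum_\beta\sum_jx_j^2d_jP_j(\beta)^2\ll e^{4L}\sum_jx_j^2d_j^2 . \]
Finally, by (\ref{weyl}),
\begin{align*}
\sum_jx_j^2\mu_j^{-2}&\ll\sum_{|j|>J}\mu_j^{-4}+\sum_j\min(1,\rho^2\mu_j^2)\,\mu_j^{-4}\ll J^{-1/3}+\rho,\\
e^{-2\delta L}\sum_jx_j^2\mu_j^{12}&\ll e^{-2\delta L}(\rho^{-13}+J^{13/3})\ll\rho .
\end{align*}
Since $\rho\le J^{-1/3}$, the proposition follows.
\end{proof}

\subsection{The main result}
For any real symmetric matrix $X$, list the eigenvalues $\lambda_j(X)$, $j\ne0$, as in the introduction. The Hoffman--Wielandt inequality \cite{HW}, applied after adjoining enough zero rows and columns, gives
\begin{equation}\label{hw}
\sum_j(\lambda_j(X)-\lambda_j(X'))^2\le\|X-X'\|_{\HS}^2
\end{equation}
for real symmetric matrices $X,X'$ of the same size.

\begin{thm}\label{thm1}
There is $\eta>0$, depending only on $M$, such that
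\[ \Bigl(\sum_{j\ne0}\bigl(\lambda_j(L)-\tfrac12\kappa_je^{2L}\bigr)^2\Bigr)^{1/2}\ll e^{(2-\eta)L}. \]
\end{thm}

\begin{proof}
Take $J=\lfloor e^{\delta L/50}\rfloor$. Let $X$ be the matrix with entries $\sqrt2\,e^{-L}P_j(\gamma)$, with rows indexed by $\gamma\in\PP(L)$ and columns by $|j|\le J$. Put $K=\diag(\mu_j^{-1})$ and $\Sigma=\diag(\sigma_j)$, over the same range of $j$. Then $2e^{-2L}B_J=XKX^{T}$. This has the same nonzero eigenvalues, with multiplicity, as $HKH$, where $H=(X^TX)^{1/2}$.

Proposition \ref{cov} and (\ref{weyl}) say that $\|H^2-\Sigma^2\|\ll e^{-\delta L}J^2$ in operator norm. For positive semidefinite matrices one has $\|H-\Sigma\|\le\|H^2-\Sigma^2\|^{1/2}$. As $H$, $K$ and $\Sigma$ have bounded norm and size $2J$, we get
\[ \|HKH-\Sigma K\Sigma\|_{\HS}^2\ll e^{-\delta L}J^3\ll J^{-1/3}. \]

Now $\Sigma K\Sigma=\diag(\kappa_j)$. The function $\coth(\pi\mu/2)/(1+\mu^2)$ is odd, and is positive and strictly decreasing for $\mu>0$. So $\lambda_j(\Sigma K\Sigma)=\kappa_j$ for $|j|\le J$. Also $\sum_{|j|>J}\kappa_j^2\ll J^{-1/3}$ by (\ref{weyl}). Combining these facts with Proposition \ref{lowrank} and two applications of (\ref{hw}), we obtain
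\[ \sum_j\bigl(2e^{-2L}\lambda_j(L)-\kappa_j\bigr)^2\ll J^{-1/3}. \]
This is the theorem with $\eta=\delta/300$.
\end{proof}

Computing $\|\Lambda_L\|_{\HS}$ from the eigenvalues gives the mean square of the linking numbers.

\begin{cor}
We have
\[ \sum_{\alpha,\beta\in\PP(L)}\lk(\alpha,\beta)^2=\frac{\pi^2e^{4L}}{16V^2}\sum_j\frac{\coth^2(\pi\mu_j/2)}{(1+\mu_j^2)^2}+O\bigl(e^{(4-\eta)L}\bigr). \]
\end{cor}

\begin{cor}
The limits of $e^{-2L}\lambda_j(L)$ determine $V$ and every $\mu_j$.
\end{cor}

\begin{proof}
These limits are the numbers $\kappa_j/2$. By (\ref{kappa}) and (\ref{weyl}), $j^{2/3}\kappa_j\to\frac\pi2(6\pi^2)^{-2/3}V^{-1/3}$ as $j\to+\infty$, which gives $V$. Then $\kappa_j$ determines $\mu_j$, by the monotonicity noted above.
\end{proof}

\section{The limit distribution}\label{seclaw}

We need the central limit theorem for periodic orbits, due to Lalley \cite{Lal1} and, in the form we use, Cantrell and Sharp \cite{CaS}. The flow $\varphi_t$ is a contact Anosov flow whose measure of maximal entropy is $m$, and for it the theorem reads as follows. Let $f$ be a smooth real function on $SM$ with $\int f\,dm=0$, and suppose that
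\[ \sigma^2=\lim_{T\to\infty}\frac1T\int\Bigl(\int_0^Tf\circ\varphi_t\,dt\Bigr)^2dm \]
is positive. If $\gamma$ is uniformly distributed in $\PP(L)$, then $L^{-1/2}\int_\gamma f$ converges in distribution to a centered normal variable of variance $\sigma^2$.

\begin{thm}\label{thm2}
Fix $r\ge2$, and choose $\gamma_1,\dots,\gamma_r$ independently and uniformly from $\PP(L)$. As $L\to\infty$,
\[ \Bigl(\frac{\lk(\gamma_p,\gamma_q)}L\Bigr)_{p<q}\longrightarrow\Bigl(\sum_{j\ne0}\kappa_jZ_{j,p}Z_{j,q}\Bigr)_{p<q} \]
in distribution, where the $Z_{j,p}$ are independent standard normal variables. In particular, the limit law of a single linking number has characteristic function
\begin{equation}\label{char}
\prod_{j\ne0}(1+\kappa_j^2\tau^2)^{-1/2}.
\end{equation}
\end{thm}

\begin{proof}
Fix $J$. A nonzero form $\omega=\sum_{|j|\le J}a_j\omega_j$ has mean zero on $SM$, because it is odd in $v$. By Proposition \ref{corr}, its variance is $\sigma^2=\sum a_j^2\sigma_j^2>0$. So by the central limit theorem and the Cram\'er--Wold device, the vector $(L^{-1/2}P_j(\gamma_p))_{|j|\le J}$ converges in distribution to $(\sigma_jZ_{j,p})_{|j|\le J}$. These vectors are independent for different $p$, and $\sigma_j^2/\mu_j=\kappa_j$. Hence, jointly in $p<q$,
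\[ \frac{B_J(\gamma_p,\gamma_q)}L\longrightarrow\sum_{|j|\le J}\kappa_jZ_{j,p}Z_{j,q}. \]
The right side converges in $L^2$ as $J\to\infty$, since $\sum\kappa_j^2<\infty$. On the other hand, Proposition \ref{lowrank} and (\ref{pgt}) give
\[ \limsup_{L\to\infty}\ \mathbb E\Bigl(\frac{\lk(\gamma_p,\gamma_q)-B_J(\gamma_p,\gamma_q)}L\Bigr)^2\ll J^{-1/3}. \]
Testing against a bounded Lipschitz function, and letting first $L$ and then $J$ tend to infinity, proves the convergence. Formula (\ref{char}) follows from $\mathbb E\,e^{i\tau ZZ'}=(1+\tau^2)^{-1/2}$.
\end{proof}

The law (\ref{char}) has fourth cumulant $6\sum\kappa_j^4>0$, so it is not Gaussian. Its characteristic function decays faster than any power of $\tau$, so it has a smooth density, and in particular no atom at $0$. This gives our last statement.

\begin{cor}
Let $\phi(L)\ge0$ be any function with $\phi(L)=o(L)$. The proportion of pairs $\alpha,\beta\in\PP(L)$ which are disjoint and satisfy $|\lk(\alpha,\beta)|>\phi(L)$ tends to $1$ as $L\to\infty$.
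\end{cor}

\end{document}
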